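# Exact noise thresholds for formulas and random DAGs of every fan-in

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact noise threshold for reliable computation by formulas of even fan-in, a problem left open by Evans and Schulman and by Unger. We prove that the same constant is the optimal threshold for broadcasting on random DAGs of logarithmic width, for every in-degree. This proves a conjecture of Makur, Mossel and Polyanskiy. Finally, for arbitrary layered DAGs with noisy edges and large in-degree $d$, we improve the Evans–Schulman impossibility condition $d(1-2\delta)^2<1$ to the asymptotically sharp constant $\pi/2$.

## 1. Problems and results

Throughout, bits are $\pm1$.

### Noisy formulas

A formula is a tree of Boolean gates whose leaves are variables or constants. In von Neumann's model [1], each gate output is flipped independently with probability $\varepsilon$. Call $\varepsilon$ *tolerable for fan-in $d$* if there is $\Delta>0$ such that every Boolean function has a formula of fan-in at most $d$ that errs with probability at most $\frac12-\Delta$ on every input.

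After Pippenger's first upper bound [2], the exact threshold was found in the following cases:

- $d=3$, by Hajek and Weller [3];
- all odd $d$, by Evans and Schulman [6];
- $d=2$, by Evans and Pippenger [4] (lower bound) and Unger [7] (computer-assisted upper bound).

For even $d\ge4$, even the existence of a threshold was open [6, 7, 9]. To my knowledge, the best bounds came from the neighbouring odd fan-ins. For $d=4$ they are $1/6$ and $7/30$.

### Broadcasting on random DAGs

The model of Makur, Mossel and Polyanskiy [8, 9] has layers of sizes $L_0=1,L_1,L_2,\dots$. Each vertex of layer $k\geq1$ draws $d$ parents independently and uniformly from layer $k-1$, which defines a random graph $G$. Each edge flips the bit it carries independently with probability $\delta\in(0,\frac12)$. Each vertex applies a Boolean gate to the $d$ bits it receives. The gates are chosen without seeing $G$, and we allow a different gate at each vertex.

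Let $\mathrm{TV}_k(G)$ be the total variation distance between the laws of the whole layer $k$ under the two values of the root, given $G$. *Reconstruction is impossible* if $\mathrm{TV}_k(G)\to0$ almost surely.

Makur, Mossel and Polyanskiy found the thresholds of majority gates for $d\ge3$ and of NAND gates for $d=2$. They conjectured that no choice of gates beats majority when $L_k=O(\log k)$; see [8, Section I] for $d=3$ and [9] for general $d$. For odd $d$ they proved this for decoders that read a single vertex [9]. For decoders that read the whole layer, the best general result was the Evans–Schulman bound [5]. It gives impossibility on every layered DAG of subexponential width when $d(1-2\delta)^2<1$.

### Results

Let $I_d$ be the expected absolute value of a sum of $d$ independent fair signs. For odd $d$ put $\rho_d=1/I_d$. For even $d=2r$ put
$$p(u)=(1+u)^r(1-u)^{r-1},\qquad \rho_d=\frac1{I_d\,p(a)},$$
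where $a$ is the unique solution in $(0,1/d)$ of
$$a\,p(a)+\int_0^a p(u)\,du=\frac1d .$$
In both cases let $\beta_d=(1-\rho_d)/2$.

| $d$ | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|
| $\beta_d$ | $(3-\sqrt7)/4$ | $1/6$ | $\approx0.1973$ | $7/30$ | $\approx0.2498$ | $19/70$ |

**Theorem 1.** For every $d\ge2$, a noise level $\varepsilon\in(0,\frac12]$ is tolerable for fan-in $d$ if and only if $\varepsilon<\beta_d$.

Both directions are new for every even $d\ge4$.

**Theorem 2.** Consider the random DAG with in-degree $d\ge2$.

(a) If $\delta\ge\beta_d$ and $L_k=O(\log k)$, then reconstruction is impossible for every choice of gates.

(b) If $\delta<\beta_d$ and $L_k\ge A(d,\delta)\log k$ for all large $k$, then $\inf_k\mathbb E\,\mathrm{TV}_k(G)>0$ for a suitable gate used at every vertex. One may take majority for odd $d$, and $-\operatorname{sgn}(x_1+\dots+x_d-1)$ for even $d$.

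Part (a) is new for every $d$, and part (b) for even $d\ge4$. Thus the conjecture holds for all odd $d$, including at the critical noise level, and NAND is optimal for $d=2$. For even $d\ge4$ majority is not optimal, since its threshold is $\beta_{d-1}<\beta_d$.

**Theorem 3.** For every $0<c<\sqrt{\pi/2}$ there are $d_0$, $A$ and $\lambda<1$ with the following property. Let $d\ge d_0$ and $1-2\delta\le c/\sqrt d$. Take any layered DAG without multiple edges, with in-degrees at most $d$, edge noise $\delta$ and arbitrary gates. Then $\mathrm{TV}_k\le AL_k\lambda^k$. The constant $\sqrt{\pi/2}$ cannot be increased.

In Theorem 3 the gates may depend on the graph, whereas in Theorem 2 they may not. We do not determine the threshold for circuits in which a noisy gate output is shared by several gates.

### Method

The starting point is Mailler and Steiner's analysis of multi-drawing Pólya urns [10]. They view the urn as a labelled random DAG whose genealogies are locally trees. On a tree, laws evolve by a stochastic tensor, which forgets its inputs if its ergodicity coefficients [11] sum to less than one.

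For worst-case noisy gates, that criterion gives only Pippenger's condition $d(1-2\varepsilon)<1$. We make it sharp by computing the coefficients pointwise, in a weighted metric. Related weights appear in [3, 6, 7]. The weight for even $d$ is new, and is built from chords of a parabola.

We then apply the local-tree argument to two copies of the broadcast process, which together form a layered $d$-drawing urn with four colours. An entropy pigeonhole argument, in the spirit of the pinning lemma [13], passes from single vertices to whole layers. The optimization in Section 2 is reminiscent of Hoeffding [12].

## 2. A sharp contraction inequality

In this section $\rho=\rho_d$. For $f:\{\pm1\}^d\to[-1,1]$ and $y\in[-1,1]^d$, write $f(y)=\mathbb Ef(Y)$, where the $Y_i$ are independent signs with means $y_i$. This extension is multilinear, and
$$\mathbb E[f(Y)(Y_i-y_i)]=(1-y_i^2)\,\partial_if(y).\tag{1}$$

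**The weight.** For odd $d$ put $a=0$ and $w(u)=1-|u|$. For even $d$ put
$$q=\frac1d,\qquad b=1-da,\qquad\theta=a+b,\qquad C=1+a+\frac{ab}{1-q}.$$
On $[0,q]$ the function $p$ is increasing and $1\le p(u)\le1+u$. Hence $a$ exists, is unique, and satisfies $2a<q\le2a+\frac32a^2$. It follows that
$$\frac1{2d+3/4}\le a<\frac q2,\qquad q\le\frac12<b<0.6,\qquad\frac12<\theta<1.\tag{2}$$

The line $1+ab-\theta u$ is the chord of the parabola $1-u^2$ between $u=a$ and $u=b$. Since $bq=q-a$, it meets the line $C(1-u)$ at $u=q$. In particular $C(1-q)\le 1-q^2$, so $1<C\le1+q$. Define
$$w(u)=\min\{\,1-a^2,\;\;1+ab-\theta|u|,\;\;C(1-|u|)\,\}.$$
This function is even, concave and piecewise affine, with breakpoints $\pm a,\pm q$, and $w(\pm1)=0$.

**Proposition 4.** For all $f:\{\pm1\}^d\to[-1,1]$ and $y\in[-1,1]^d$,
$$\rho\sum_iw(y_i)\,|\partial_if(y)|\le w(\rho f(y)).$$
The inequality is strict if $|y_i|\ne a$ for every $i$.

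**Proof.** By negating $f$ and some of its variables, we may assume that $f(y)\le0$ and that all $\partial_if(y)\ge0$. Put
$$\Phi_\mu(f,y)=\sum_iw(y_i)\partial_if(y)-\mu f(y).$$
It suffices to prove, for each piece $\alpha-\mu|u|$ of $w$ and for all $f$ and $y$, that
$$\rho\,\Phi_\mu(f,y)\le\alpha,\quad\text{strictly if no }|y_i|\text{ equals }a.\tag{3}$$

For fixed $f$, the function $\Phi_\mu$ is affine in each $y_i$ on every interval where $w$ is affine. It is therefore a weighted average of its values at the points obtained by moving coordinates to the ends of their intervals. We call this *rounding*. A coordinate in the interior of its interval gives positive weight to both ends.

**Odd $d$.** Here $\alpha=\mu=1$. Round to $\{0,\pm1\}^d$. At a point with $m$ zero coordinates, let $S_m$ be the sum of the corresponding $Y_i$. By (1),
$$\Phi_1=\mathbb E[f(Y)(S_m-1)]\le\mathbb E|S_m-1|=I_{m+1}\le I_{d+1}=I_d .$$
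If no $y_i$ is zero, a point with $m=0$ has positive weight, and $I_1<I_d$. This proves (3).

**Even $d$: preliminaries.** We may assume $y\in[-q,q]^d$. Indeed, a coordinate with $|y_i|>q$ rounds to $\pm q$ and $\pm1$. At $y_i=\pm1$ we can freeze that variable in $f$ and then reset $y_i$ to $q$, without changing $\Phi_\mu$.

Put
$$S=\sum_i Y_i,\qquad \tau=\mu+\sum_i y_i,\qquad V=\sum_i\frac{w(y_i)}{1-y_i^2}(Y_i-y_i).$$
By (1), $\Phi_\mu(f,y)=\mathbb E[f(Y)(V-\mu)]$. We compare it with
$$\Psi_\mu(f,y)=\sum_i(1-y_i^2)\partial_if(y)-\mu f(y)=\mathbb E[f(Y)(S-\tau)].$$
For odd $t$ let $g_t=\operatorname{sgn}(S-t)$.

On the set $E=[-q,-a]\cup[a,q]$ we have $w(u)\le1-u^2$. If $\xi$ is centred and independent of $X$, then $\mathbb E|X+s\xi|$ is nondecreasing in $s\ge0$. Since $S$ is even, for $y\in E^d$ we obtain
$$\Phi_\mu(f,y)\le\mathbb E|S-\tau|=\Psi_\mu(g_t,y)\quad\text{for any odd }t\text{ with }|t-\tau|\le1.\tag{4}$$

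Let $\pi_i=\partial_ig_t(y)=\mathbb P(S-Y_i=t)$. This is positive when $t=\pm1$ and $y\in(-1,1)^d$. Applying (1) to the indicator of $\{S-Y_i=t\}$ gives
$$\sum_{j\ne i}(1-y_j^2)\,\partial_j\partial_ig_t(y)=\pi_i\Big(t-\sum_{j\ne i}y_j\Big).$$
So, as a function of $y_i$, the quantity $\Psi_\mu(g_t,y)$ is a constant plus $\pi_i[-y_i^2+(t-\mu-\sum_{j\ne i}y_j)y_i]$. With $z=t-\mu-\sum_jy_j$, this says that
$$\text{replacing }y_i\text{ by }v\text{ changes }\Psi_\mu(g_t,y)\text{ by }\pi_i(v-y_i)(z-v).\tag{5}$$
In particular $\partial_i\Psi_\mu(g_t,y)=\pi_i(z-y_i)$.

Write $\mathbf u=(u,\dots,u)$ and $h(u)=g_1(\mathbf u)$. With $I=I_d=d2^{-d}\binom dr$, we have $h'=Ip$ and $h(0)=-Iq$. The definitions of $a$ and $\rho$ say that $\rho h'(a)=1$ and $\rho h(a)=-a$. Thus
$$\rho\,\Psi_\mu(g_1,\mathbf a)=1-a^2+\mu a,\qquad\frac d{du}\Psi_\mu(g_1,\mathbf u)=h'(u)\big(1-\mu-(d+1)u\big).\tag{6}$$
By symmetry, $\Psi_\mu(g_{-1},-y)=\Psi_{-\mu}(g_1,y)$.

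**First piece: $(\alpha,\mu)=(1-a^2,0)$.** The $i$-th summand of $V$ is $w(y_i)/(1+y_i)$ if $Y_i=1$, and $-w(y_i)/(1-y_i)$ otherwise. By concavity of $w$, these values are at least $w(q)/(1+q)$ and $-w(q)/(1-q)$ respectively. So on $\{S\ge2\}$,
$$V\ge w(q)\Big(\frac{r+1}{1+q}-\frac{r-1}{1-q}\Big)=\frac{w(q)}{1-q^2}>0.$$
Similarly $V<0$ on $\{S\le-2\}$. Replacing $f$ by the maximizer $\operatorname{sgn}V$, we may assume that $f=\operatorname{sgn}S$ outside $\{S=0\}$.

Fix this $f$. On $[-q,q]$ the weight $w$ agrees with $\min\{1-a^2,1+ab-\theta|u|\}$, and the latter equals $1-u^2$ on $D=\{\pm a,\pm b\}$. Rounding with this second weight writes $\Phi_0(f,y)$ as an average of values $\Psi_0(f,v)$ with $v\in D^d$. Since $S-\tau$ is constant on $\{S=0\}$,
$$\Psi_0(f,v)\le\max\{\Psi_0(g_1,v),\Psi_0(g_{-1},v)\}=\max\{\Psi_0(g_1,v),\Psi_0(g_1,-v)\}.$$

Let $v$ maximize $\Psi_0(g_1,\cdot)$ on $D^d$. Apply (5) with new value $a$. A coordinate equal to $b$ forces $z\ge a$, and a negative coordinate forces $z\le a$.

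These two kinds of coordinate cannot both occur. If they did, then $z=a$, and changing $b$ to $a$ would give a maximizer with $z>a$ and a negative coordinate. A negative coordinate without any $b$ is also impossible, since then $z\ge1-(d-2)a>a$.

So $v\in\{a,b\}^d$. If $j$ coordinates equal $b$, then $z=b-j(b-a)$, which forces $j\le1$. For $j=1$ we have $z=a$, so the value is the same as at $\mathbf a$.

By (6), $\rho\Psi_0(f,v)\le1-a^2$ on $D^d$. Equality requires that all coordinates of $v$ have the same sign and that at most one has modulus $b$.

Suppose now that no $|y_i|$ equals $a$. If some $|y_i|<a$, a point with mixed signs has positive weight in the rounding. Otherwise a point with all moduli equal to $b$ has positive weight. This proves (3) for the first piece.

**Second piece: $(\alpha,\mu)=(1+ab,\theta)$.** Round the coordinates in $(-a,a)$ to $\pm a$, so that $y\in E^d$. If no $|y_i|$ was equal to $a$, then a point with no coordinate equal to $+a$ receives positive weight. Since $|\tau|<2$, inequality (4) leaves only $t=\pm1$.

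*Case $t=1$.* Let $y$ maximize $\Psi_\theta(g_1,\cdot)$ on $E^d$. By (5), a negative coordinate forces $z\le a$. A coordinate $y_i>a$ forces $z\ge y_i>a$. In that event no coordinate is negative, so $z<1-\theta-da=-a$, a contradiction.

Hence each coordinate either equals $a$ or is at most $-a$. If $j$ coordinates are negative, then $z\ge(2j-1)a$. So $j\le1$. If $j=1$, then $z=a$ and the value is the same as at $\mathbf a$. By (6) the maximum is $(1+ab)/\rho$, and every maximizer has a coordinate equal to $a$.

*Case $t=-1$.* Here $z-y_i\le q-\theta<0$, so the maximum is at $-\mathbf q$. By (6),
$$\rho\,\Psi_\theta(g_{-1},-\mathbf q)=1+ab-2\theta a+J,\qquad J=\int_a^q\frac{p(u)}{p(a)}\big(1+\theta-(d+1)u\big)\,du.$$
The interval has length $bq$, and on it $p(u)/p(a)\le(1+u)/(1+a)\le1+0.6q$. The linear factor is positive there. By (2), its mean is
$$\theta+\tfrac12(\theta-2a-q)\le\tfrac32\theta(1-0.6q).$$
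Also $bq/a\le1+0.75q$, again by (2). Therefore
$$\frac J{2\theta a}\le\frac34(1-0.36q^2)(1+0.75q)<1,$$
both for $q=\frac12$ and for $q\le\frac14$. The two cases prove (3) for the second piece.

**Third piece: $(\alpha,\mu)=(C,C)$.** We show that (3) is always strict. Round to $E^d$ as before. Now $0<\tau<4$, so (4) leaves $t=1$ and $t=3$. We maximize each over all of $[-q,q]^d$. Note that $\Psi_C(g_1,\mathbf 0)=I(1+Cq)$.

*Case $t=1$.* By (5), every coordinate of a maximizer is the point of $[-q,q]$ nearest to $z$. So the maximizer lies on the diagonal, and by (6) it is at $u=-(C-1)/(d+1)$. Since $p\le1$ on $[-1,0]$, integrating (6) gives
$$\Psi_C(g_1,y)\le I\Big(1+Cq+\frac{(C-1)^2}{2d+2}\Big).\tag{7}$$

*Case $t=3$.* Here $z-y_i\ge1-2q\ge0$, so the maximum is at $\mathbf q$. At that point
$$\Psi_C(g_3,\mathbf q)=\Psi_C(g_1,\mathbf q)+2(C-1)\mathbb P(S=2),\qquad\mathbb P(S=2)\le\frac{I(1+q)^2}{d+2}\le\frac98Iq.$$
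Since $p\ge1$ on $[0,q]$, (6) gives $\Psi_C(g_1,\mathbf q)\le\Psi_C(g_1,\mathbf 0)-Iq\big(C-1+\frac{1+q}2\big)$. Using $C-1\le q$, we get
$$\Psi_C(g_3,\mathbf q)-\Psi_C(g_1,\mathbf 0)\le Iq\Big(\frac{3q}4-\frac12\Big)<0.$$
So the bound in (7) covers $t=3$ as well.

As $\rho I=1/p(a)$, it remains to check that
$$C\,(p(a)-q)>1+\frac{(C-1)^2}{2d+2}.\tag{8}$$
For $d=2$ we have $a=(\sqrt7-2)/3$. For $d=4$, $a$ solves $2a+\frac32a^2-\frac43a^3-\frac54a^4=\frac14$. The rounded values are:

| $d$ | $a$ | $C$ | $p(a)$ | left side of (8) | right side of (8) |
|---|---|---|---|---|---|
| 2 | 0.21525 | 1.4604 | 1.2153 | 1.045 | 1.035 |
| 4 | 0.11605 | 1.1990 | 1.1010 | 1.020 | 1.004 |

For $d\ge6$, (2) gives $a\ge0.47q$ and $C\ge1+\frac32a$. It also gives $p(a)\ge(1+a)(1-(r-1)a^2)\ge1+\frac34a$. Since $C(1-q)=1-q+a(1+b-q)$,
$$C(p(a)-q)\ge1-q+a\Big(\frac94-q+\frac98a\Big)\ge1-q+0.47q\cdot\frac{13}6>1+\frac q{84}.$$
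The right side of (8) is at most $1+q/84$. ∎

**Corollary 5 (trees forget).** There is a sequence $\gamma_n\downarrow0$, depending only on $d$, with the following property. Take any formula of fan-in at most $d$ whose gates have noise levels in $[\beta_d,\frac12]$. Changing any set of leaves of depth at least $n$ changes the mean of the output by at most $\gamma_n$.

**Proof.** The inputs of a gate in a formula are independent. So a gate acts on means by $y\mapsto\rho f(y)$ for some $[-1,1]$-valued $f$, any extra noise being absorbed in $f$.

Give $[-\rho,\rho]$ the metric $\operatorname{dist}(u,v)=|\int_u^vds/w(s)|$. It dominates $|u-v|$ and has finite diameter $R_0$. Let $\omega(R)$ be the maximum of $\operatorname{dist}(\rho f(y),\rho f(y'))$ over all $f$ and all $y,y'\in[-\rho,\rho]^d$ with $\max_i\operatorname{dist}(y_i,y_i')\le R$. The maximum exists by compactness.

We claim that $\omega(R)<R$ for $R>0$. Average $f$ over the coordinates with $y_i=y_i'$, so that it no longer depends on them, and reset these coordinates to a value of modulus different from $a$. Move the other coordinates from $y_i$ to $y_i'$ in unit time, at constant speed in the metric. At all but finitely many times no coordinate has modulus $a$. At those times Proposition 4 shows that the output moves at speed less than $R$. This proves the claim.

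The function $\omega$ is nondecreasing and, by compactness, right-continuous. So its iterates at $R_0$ decrease to $0$. Absorb the unchanged leaves into their gates and induct upwards from depth $n-1$. This gives the corollary with $\gamma_n=\omega^{\circ(n-1)}(R_0)$. ∎

## 3. Formulas: proof of Theorem 1

**Impossibility.** Let $\varepsilon\ge\beta_d$ and $\Delta>0$, and choose $n$ with $\gamma_n<4\Delta$. A formula has at most $d^{n}$ leaves of depth less than $n$. So a function that depends on more than $d^n$ variables depends on one that occurs only at depth at least $n$. By Corollary 5, flipping this variable changes the output mean by less than $4\Delta$. The error probability therefore exceeds $\frac12-\Delta$ on some input.

**Possibility.** For odd $d$ and for $d=2$, every $\varepsilon<\beta_d$ is tolerable by [6] and [4]. For the remaining cases we use the following lemma.

**Lemma 6.** Let $d$ be even, $\rho_d<\sigma<1$, $\psi=-\sigma h$ and $\chi=\psi\circ\psi$. Then $\chi$ has exactly three fixed points $y_-<y_*<y_+$ in $[-1,1]$. Its iterates converge monotonically to $y_+$ on $(y_*,1]$ and to $y_-$ on $[-1,y_*)$. The map $\psi$ fixes $y_*$ and exchanges $y_+$ and $y_-$.

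**Proof.** The map $\psi$ is decreasing, with $\psi(a)>a$ and $\psi(q)\le0$. So its fixed point $y_*$ lies in $(a,q)$. The function $uh'(u)+h(u)$ increases on $[0,q]$ and vanishes at $a$. Hence
$$|\psi'(y_*)|=\frac{y_*h'(y_*)}{-h(y_*)}>1.$$
Since $\chi$ is increasing and maps into $[-\sigma,\sigma]$, it has a further fixed point on each side of $y_*$.

The function $|\psi'|^{-1/2}$ is a multiple of $(1+u)^{-r/2}(1-u)^{-(r-1)/2}$, which has positive second derivative. Equivalently, $\psi$ has negative Schwarzian derivative. This property is preserved by composition, so $(\chi')^{-1/2}$ is strictly convex. Thus $\chi'=1$ at most twice, and by Rolle's theorem $\chi$ has at most three fixed points. The other claims follow from monotonicity. ∎

Let $d\ge4$ be even and $\sigma=1-2\varepsilon>\rho_d$. Call a real function of the input variables *approximable* if it is a limit of output means of formulas. Approximable functions are closed under limits, and under applying a noisy gate to independent copies.

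The noisy gate $-g_1$ applies $\psi$ to the common mean of its inputs. By Lemma 6, if $\varphi$ is approximable and never equals $y_*$, then $y_{\operatorname{sgn}(\varphi-y_*)}$ is approximable.

Call a Boolean function $U$ *encodable* if $y_U$ is approximable. Variables and constants are encodable. Applying $\psi$ shows that the negation of an encodable function is encodable.

Let $U$ and $U'$ be encodable. Take a complete tree of gates $-g_1$ of depth $2m$. Feed $y_U$ to the leaves below the first $r$ children of the root, and $y_{U'}$ to the other leaves. The output mean is strictly increasing in each leaf mean, with derivative at most $\sigma^{2m}$. It equals $y_\pm$ when $U=U'=\pm1$. By symmetry it takes a single value $y_0\in(y_-,y_+)$ in the two mixed cases.

If $y_0\ne y_*$, it follows that AND or OR of $U,U'$ is encodable. If $y_0=y_*$, replace one leaf in each half by the constant $y_+$. Both mixed values now exceed $y_*$, and every value has moved by at most $4\sigma^{2m}$. For large $m$ this encodes OR. Hence all Boolean functions are encodable.

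Finally, fix an approximable constant $y_0\in(y_-,y_+)$, as obtained above. The constant $0$ is approximable by a chain of identity gates. Use a three-input gate in which a control bit of mean $0$ selects either a bit of mean $y_U$ or the negation of a bit of mean $y_0$. Its output mean is $\sigma(y_U-y_0)/2$. This has the sign of $U$, and its modulus is bounded below independently of $U$. So $\varepsilon$ is tolerable. ∎

## 4. Random DAGs: proof of Theorem 2

Put $\sigma=1-2\delta$. We may regard each edge as copying its input with probability $\sigma$ and otherwise sending a fresh fair bit.

### Part (a)

Given $G$, the layers $X_k$ form a Markov chain. Let $K_{s,e}$ be its transition matrix from layer $s$ to layer $e$. Define the overlaps
$$o_{s,e}(x,x')=\sum_v\min\{K_{s,e}(x,v),K_{s,e}(x',v)\},\qquad O_{s,e}(x,x')=\mathbb E_G\,o_{s,e}(x,x').$$
The *type* of a pair $(x,x')$ of configurations of one layer is the empirical distribution of the pairs $(x_j,x_j')\in\{\pm1\}^2$. Distances between types are measured in total variation.

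**Lemma 7.** Let $u<e$ and $L_{u+1}\le N$. If the types of $(x,x')$ and $(z,z')$ in layer $u$ are within $\zeta$, then
$$O_{u,e}(x,x')\ge O_{u,e}(z,z')^2\exp(-\zeta dN/\delta).$$

**Proof.** Parents are drawn uniformly, so $O_{u,e}$ is invariant under permutations of layer $u$ applied to both arguments. We may therefore assume that the two pairs differ in at most $\zeta L_u$ positions.

Let $m$ be the number of edges from these positions to layer $u+1$. Changing the input of an edge multiplies each of its output probabilities by at least $\delta$. Hence $o_{u,e}(x,x')\ge\delta^mo_{u,e}(z,z')$. By Cauchy–Schwarz and $o_{u,e}\le1$,
$$O_{u,e}(z,z')^2\le\mathbb E[\delta^mo_{u,e}(z,z')]\;\mathbb E[\delta^{-m}]\le O_{u,e}(x,x')\,(1+\zeta/\delta)^{dN}.\qquad∎$$

**Lemma 8.** Let $K$ be a finite channel, and let $X,X'$ be i.i.d. inputs. Let $W$ be the output on input $X$, and let $\mathcal I$ be the mutual information of $X$ and $W$ in nats. Then
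$$\mathbb E\sum_v\min\{K(X,v),K(X',v)\}\ge\tfrac12\exp(-2\mathcal I).$$

**Proof.** Let $\nu$ be the law of $W$ and $B=\sum_v\sqrt{K(X,v)K(X',v)}$. By Cauchy–Schwarz and Jensen,
$$\mathbb EB=\sum_v\Big(\mathbb E\sqrt{K(X,v)}\Big)^2\ge\Big(\sum_v\mathbb E\sqrt{\nu(v)K(X,v)}\Big)^2=\Big(\mathbb E\sqrt{\tfrac{\nu(W)}{K(X,W)}}\Big)^2\ge\exp(-\mathcal I).$$
Also $B^2\le(\sum_v\min)(\sum_v\max)\le2\sum_v\min$. Taking expectations and using $\mathbb EB^2\ge(\mathbb EB)^2$ finishes the proof. ∎

**Proposition 9.** Let $\delta\ge\beta_d$. For every $\xi>0$ there are $T$ and $N_0$ with the following property. If $N\ge N_0$ and the layers $k,\dots,k+T$ have size at most $N$, then
$$O_{k,k+T}(x,x')\ge\exp(-\xi N)\quad\text{for all }x,x'.$$

**Proof.** Choose $\eta>0$ with $(2\delta)^{d\eta}\ge\exp(-\xi)$. Suppose one of the layers $k+1,\dots,k+T$ has size at most $\eta N$. Then with probability at least $\exp(-\xi N)$ all edges into it send fresh bits, and the claim follows. So assume that all these layers are larger than $\eta N$. Put $\zeta=\xi\delta/(4d)$.

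*Step 1: the type of a pair forgets its start.* Run two chains on the same graph with independent noise. We claim that there are $t$ and $\kappa>0$, independent of $T$, for which the following holds when $N$ is large.

> For every $s\in[k,k+T-t]$ there is a distribution $\tau_s$ such that, from any starting pair in layer $s$, the type in layer $s+t$ is within $\zeta$ of $\tau_s$ with probability at least $1-\exp(-\kappa N)$.

Here the probability is over both the graph and the noise.

Choose $t$ with $\gamma_t/\sigma\le\zeta/4$. Fix a vertex $v$ of layer $s+t$. Except with probability at most $d^{2t}/(\eta N)$, its genealogy back to layer $s+1$ is a tree. In that case a noisy copy of the bit at $v$ is the output of a formula with $\delta$-noisy gates, whose leaves are bits of layer $s$. By Corollary 5, the mean of the bit at $v$, given $G$, varies by at most $\gamma_t/\sigma$ as layer $s$ varies.

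Given $G$, the two chains are independent. So the expected type in layer $s+t$ varies by at most $\zeta/4+o(1)$ with the starting pair. Let $\tau_s$ be its value for one fixed starting pair.

It remains to prove concentration. Given the pair of configurations in one layer, the pairs of bits at the vertices of the next layer are independent. Their expected type is a $d$-Lipschitz function of the current type, since each vertex makes $d$ uniform draws. Apply Hoeffding's inequality in each of the $t$ layers. The final type is then within $\zeta/4$ of a deterministic point, except with probability $\exp(-\kappa N)$. On that event it is within $\zeta/2+o(1)$ of its expectation. This proves the claim.

*Step 2: some typical pair has large overlap.* Choose $n$ with $(\log4)/n<\min\{\kappa,\xi/8\}$. Put $T=nt+1$ and $e=k+T$.

Start one chain from a fixed configuration in layer $k$. The conditional entropies $H(X_e\mid X_{k+it},G)$, for $0\le i\le n$, all lie in $[0,N\log2]$. By the Markov property there are therefore $s=k+it$ and $u=s+t<e$ with
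$$I(X_u;X_e\mid X_s,G)=H(X_e\mid X_s,G)-H(X_e\mid X_u,G)\le\frac{N\log2}n.$$

Let $X_u'$ be a conditionally independent copy of $X_u$ given $(X_s,G)$. The pair $(X_u,X_u')$ is independent of the edges after layer $u$. Lemma 8, applied conditionally, and Jensen's inequality give
$$\mathbb E\,O_{u,e}(X_u,X_u')\ge\tfrac12\,4^{-N/n}.$$
By Step 1, applied to the starting pair $(X_s,X_s)$, pairs whose type is not within $\zeta$ of $\tau_s$ contribute at most $\exp(-\kappa N)$. So for large $N$ there is a pair $(z,z')$ with type within $\zeta$ of $\tau_s$ and
$$O_{u,e}(z,z')\ge\tfrac14\,4^{-N/n}.$$

*Step 3: every pair has large overlap.* Run two chains from arbitrary $x,x'$ in layer $k$, on the same graph and with independent noise. By Step 1, with probability at least $\frac12$ their type in layer $u$ is within $2\zeta$ of the type of $(z,z')$. Convexity of total variation and Lemma 7 give
$$O_{k,e}(x,x')\ge\mathbb E\,O_{u,e}(X_u,X_u')\ge\tfrac1{32}\,16^{-N/n}\exp(-2\zeta dN/\delta)\ge\tfrac1{32}\exp(-3\xi N/4).$$
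This exceeds $\exp(-\xi N)$ for large $N$. ∎

Now let $L_k\le A\log(k+2)$ for all $k$. Apply Proposition 9 with $\xi=1/A$ and $N=A\log(k+T+2)$.

The difference of the two laws of layer $k$ equals $\mathrm{TV}_k$ times a difference of two probability measures. These are independent of the edges after layer $k$. So for large $k$,
$$\mathbb E\,\mathrm{TV}_{k+T}\le\Big(1-\min_{x,x'}O_{k,k+T}(x,x')\Big)\mathbb E\,\mathrm{TV}_k\le\Big(1-\frac1{k+T+2}\Big)\mathbb E\,\mathrm{TV}_k.$$
The harmonic series diverges, so $\mathbb E\,\mathrm{TV}_k\to0$. Since $\mathrm{TV}_k(G)$ is nonincreasing in $k$, it tends to $0$ almost surely. ∎

### Part (b)

For odd $d$ this is Theorem 1 of [9]. For even $d$ we follow the same scheme, using Lemma 6.

Use the gate $-g_1$ everywhere, and let $Z_k$ be $\sigma$ times the average of layer $k$. Averaging over the graph, the bits of layer $k$ are i.i.d. given layer $k-1$, and $\mathbb E[Z_k\mid X_{k-1}]=\psi(Z_{k-1})$.

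Pick $u\in(y_*,y_+)$. Since $\chi(u)>u$, there is $v\in(\psi(u),y_*)$ with $\psi(v)>u$. Put $J_+=[u,1]$ and $J_-=[-1,v]$. By Hoeffding's inequality, $Z_{k-1}\in J_\pm$ implies $Z_k\in J_\mp$, except with probability $\exp(-\kappa L_k)$ for some $\kappa=\kappa(d,\delta)>0$. If $L_k\ge(2/\kappa)\log k$ for large $k$, these probabilities sum to at most $\frac14$ beyond some layer $k_0$.

Couple the chains started from the two root values by using the same graph, the same copying decisions and the same fresh bits. The two configurations are then always ordered, and the order reverses at each layer.

With positive probability all edges up to layer $k_0$ copy, in which case $\{Z_{k_0},Z_{k_0}'\}=\{\pm\sigma\}$. With conditional probability at least $\frac12$, the two processes then stay in opposite intervals forever. Hence $|\mathbb EZ_k-\mathbb EZ_k'|$ is bounded below, and so is $\mathbb E\,\mathrm{TV}_k$. ∎

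## 5. Arbitrary layered DAGs: proof of Theorem 3

Genealogies need no longer be trees. We use instead the fact that the parents of a vertex are independent given the layer before them. Let $\sigma=1-2\delta\le c/\sqrt d$. All constants below depend only on $c$.

**Derivative bounds.** If a vertex has gate $f$ and its parents carry the bits $x$, then its mean is $F(x)=f(\sigma x)$. We add dummy variables if it has fewer than $d$ parents.

Apply (1) at $y=\sigma m$, with signs chosen to match those of $\partial_if(y)$. By the central limit theorem, uniformly in $f$ and $m\in[-1,1]^d$,
$$\sum_i|\partial_iF(m)|\le\sigma\,\mathbb E\Big|\sum_i\pm\frac{Y_i-y_i}{1-y_i^2}\Big|\le c\sqrt{2/\pi}+o(1)\le\lambda_0<1\tag{9}$$
for large $d$.

Let $B_{ij}=\sup_m|\partial_i\partial_jF(m)|$, so that $B_{ii}=0$. Write $\hat f$ for the Fourier coefficients of $f$. For $i\ne j$, Cauchy–Schwarz gives
$$B_{ij}^2\le\sigma^4\Big(\sum_{R\not\ni i,j}\sigma^{|R|}|\hat f(R\cup\{i,j\})|\Big)^2\le\sigma^4(1+2\sigma^2)^d\sum_{R\not\ni i,j}2^{-|R|}\hat f(R\cup\{i,j\})^2.$$
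Since $n(n-1)2^{2-n}\le3$ for all integers $n\geq2$, Parseval's identity gives $\sum_{i,j}B_{ij}^2\le K^2/d^2$, where $K=\sqrt3\,c^2e^{c^2}$. Hence
$$\sum_{i,j}B_{ij}\le K,\qquad\sum_i\Big(\sum_jB_{ij}^2\Big)^{1/2}\le\frac K{\sqrt d}.\tag{10}$$
Moreover $\sup|\partial_iF|$ is at most $\sigma$, and also at most $|\partial_iF(0)|+\sum_jB_{ij}$. So
$$\sum_i\sup|\partial_iF|^2\le(1+K)c/\sqrt d.\tag{11}$$

**Coupling.** Let $M_v$ be $F_v$ evaluated at the bits of the parents of $v$. Set $X_v=1$ exactly when $U_v\le(1+M_v)/2$, where the $U_v$ are independent and uniform on $[0,1]$. Define $M_v'$ and $X_v'$ from the other root value, using the same $U_v$.

Let $D_k$ be the maximum of $\mathbb P(X_v\ne X_v')$ over layer $k$. Define deterministic numbers $m_v$ by $m_{\rm root}=0$ and $m_v=F_v(m_{\text{parents of }v})$.

**Concentration.** Choose $\zeta>0$ with $\lambda_0+K\zeta<1$, and $t\geq1$ with $2\lambda_0^t\le\zeta/2$. Given the layers up to $l-2$, the bits of layer $l-1$ are independent with means $M$. By (11) and McDiarmid's inequality, a vertex $u$ of layer $l$ satisfies
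$$|M_u-F_u(M_{\text{parents of }u})|\le\zeta(1-\lambda_0)/2,$$
except with conditional probability $2e^{-\kappa\sqrt d}$, for some $\kappa>0$.

Fix $v$ in layer $k\ge t+2$, and put $s=k-t-2$. Let $\mathcal B$ be the event that some parent $i$ of $v$ has $|M_i-m_i|>\zeta$ or $|M_i'-m_i|>\zeta$. This event is determined by the layers up to $k-2$.

In layer $s+1$ we have $|M_u-m_u|\le2$. Iterating (9) shows that $\mathcal B$ cannot occur if the last display holds, in both chains, at every ancestor of $v$ in the layers $s+2,\dots,k-1$. Therefore
$$\mathbb P(\mathcal B\mid\text{layers up to }s)\le4t\,d^{t}e^{-\kappa\sqrt d}.\tag{12}$$

**Contraction.** Condition on both chains up to layer $k-2$, and write $\widetilde{\mathbb P}$ and $\widetilde{\mathbb E}$ for the conditional law. The pairs $(X_i,X_i')$ at the parents of $v$ are then independent. Changing one parent at a time gives
$$\widetilde{\mathbb P}(X_v\ne X_v')=\tfrac12\widetilde{\mathbb E}|M_v-M_v'|\le\sum_i\widetilde{\mathbb P}(X_i\ne X_i')\;\widetilde{\mathbb E}|\partial_iF_v(Z^{(i)})|,$$
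where $Z^{(i)}$ takes its coordinates $j<i$ from $X$ and its coordinates $j>i$ from $X'$.

Outside $\mathcal B$, multilinearity and the Efron–Stein inequality bound the last expectation by
$$|\partial_iF_v(m_{\text{parents of }v})|+\zeta\sum_jB_{ij}+\Big(\sum_jB_{ij}^2\Big)^{1/2}.$$
These bounds are deterministic. By (9) and (10), their sum over $i$ is at most $\lambda_0+K\zeta+K/\sqrt d\le\lambda_1<1$ for large $d$.

To handle $\mathcal B$, note that a disagreement at $v$ requires a disagreement at one of its at most $d^{t+2}$ ancestors in layer $s$. With (12) this yields
$$D_k\le\lambda_1D_{k-1}+4t\,d^{2t+2}e^{-\kappa\sqrt d}\,D_{k-t-2}.$$
The second coefficient tends to $0$ as $d\to\infty$. Fix $\lambda\in(\lambda_1,1)$. For large $d$, induction gives $D_k\le\lambda^{k-t-2}$. Since $\mathrm{TV}_k\le L_kD_k$, the bound follows.

**Sharpness.** We have $I_d\sim\sqrt{2d/\pi}$ and $p(a)\to1$, so $\rho_d\sim\sqrt{\pi/(2d)}$. Let $d'\in\{d-1,d\}$ be even, and suppose $1-2\delta>\rho_{d'}$.

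Take layers of size $\lceil A'\log(k+2)\rceil$ for $k\geq1$, with $A'$ large. Let layer 1 copy the root, and let each later vertex draw $d'$ distinct parents. Drawing without replacement changes the conditional means by $O(d^2/L_{k-1})$, so the proof of Theorem 2(b) still applies. Some realization of this graph therefore has $\inf_k\mathrm{TV}_k>0$. ∎

## References

1. J. von Neumann, Probabilistic logics and the synthesis of reliable organisms from unreliable components, in *Automata Studies*, Princeton, 1956.
2. N. Pippenger, Reliable computation by formulas in the presence of noise, *IEEE Trans. Inform. Theory* 34 (1988).
3. B. Hajek and T. Weller, On the maximum tolerable noise for reliable computation by formulas, *IEEE Trans. Inform. Theory* 37 (1991).
4. W. Evans and N. Pippenger, On the maximum tolerable noise for reliable computation by formulas, *IEEE Trans. Inform. Theory* 44 (1998).
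5. W. Evans and L. Schulman, Signal propagation and noisy circuits, *IEEE Trans. Inform. Theory* 45 (1999).
6. W. Evans and L. Schulman, On the maximum tolerable noise of $k$-input gates for reliable computation by formulas, *IEEE Trans. Inform. Theory* 49 (2003).
7. F. Unger, Noise threshold for universality of 2-input gates, *IEEE Trans. Inform. Theory* 54 (2008); arXiv:0711.0351.
8. A. Makur, E. Mossel and Y. Polyanskiy, Broadcasting on bounded degree DAGs, arXiv:1803.07527.
9. A. Makur, E. Mossel and Y. Polyanskiy, Broadcasting on random directed acyclic graphs, *IEEE Trans. Inform. Theory* 66 (2020); arXiv:1811.03946.
10. C. Mailler and R. Steiner, Multi-drawing Pólya urns via labelled random DAGs, arXiv:2508.20592.
11. D. Fasino and F. Tudisco, Ergodicity coefficients for higher-order stochastic processes, *SIAM J. Math. Data Sci.* 2 (2020).
12. W. Hoeffding, On the distribution of the number of successes in independent trials, *Ann. Math. Statist.* 27 (1956).
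13. A. Montanari, Estimating random variables from random sparse observations, *European Trans. Telecommunications* 19 (2008).
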